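\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\head}{head}

\title{Polynomial-Time Approximation Algorithms for\\ $\ell_p$-Shortest Path and $\ell_p$-Group Steiner Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
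We give polylogarithmic approximation algorithms for Shortest Path, Group ATSP and Group Steiner Tree with vector costs that run in polynomial time on arbitrary graphs. Earlier algorithms with such guarantees took quasi-polynomial time. For every fixed real $p\ge1$ and $\eps>0$, we approximate $\ell_p$-Shortest Path within $O(\log^{1-1/p+\eps}n)$. For integer $p$, this matches the known hardness up to $\eps$ in the exponent. For $p=\infty$ and $\ell$ cost coordinates, we obtain the factor $O(\log^9n\log\ell)$. For the two group problems with $k$ groups and fixed $p$, we obtain $O(\log^{1+\eps}n\log k)$, which improves on the best polynomial-time factor even for scalar costs.

The algorithms rest on a rounding scheme for a cut relaxation and on a recursion that guesses its splitting vertices only approximately.
\end{abstract}

\section{Introduction}
This paper concerns network design problems in which each edge carries several costs. An instance of $\ell_p$-Shortest Path consists of a directed graph $G=(V,E)$ on $n$ vertices, terminals $s$ and $t$, and a vector $c_e\in\R_{\ge0}^\ell$ for each edge. We seek an $s$-$t$ path $P$ minimizing
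\[
\|c(P)\|_p,\qquad\text{where}\qquad c(P)=\sum_{e\in P}c_e .
\]
The coordinates may stand for agents, resources or scenarios. The case $p=\infty$ is called Robust Shortest Path.

In quasi-polynomial time the problem is well understood. Li, Xu and Zhang~\cite{LXZ} obtained an $O(\log n\log\ell)$ approximation for $p=\infty$. Makarychev, Ovsiankin and Tani~\cite{MOT} obtained an $O(p\log^{1-1/p}n)$ approximation for integer $p$ in time $|E|^{O(p+\log n)}$. Carlson, Makarychev and Mosenzon~\cite{CMM} proved hardness of $\Omega(p(\log n/\log^2\log n)^{1-1/p})$ for fixed integer $p\geq2$ and of $\tilde\Omega(\log^2n)$ for $p=\infty$, assuming that NP has no subexponential-time algorithms. They asked for any polylogarithmic bound when $p$ is not an integer.

In polynomial time, polylogarithmic factors were known only for restricted graphs, such as series-parallel graphs. For general graphs and $p=\infty$, the factor $\tilde O(\sqrt n)$ of Kasperski and Zieli\'nski~\cite{KZ} was improved to $O(n^\eps\log\ell)$ by Bamas, Li and Rohwedder~\cite{BLR}. This gap between the two regimes is noted in the recent papers~\cite{Roh,TV}.

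\paragraph{Our results for $\ell_p$-Shortest Path}
For fixed $p$, we show that polynomial time suffices to reach the hardness threshold, up to an arbitrarily small loss in the exponent.

\begin{theorem}\label{thm:fixed}
For every fixed real $p\ge1$ and $\eps>0$, there is a randomized polynomial-time $O(\log^{1-1/p+\eps}n)$-approximation algorithm for $\ell_p$-Shortest Path in arbitrary directed graphs.
\end{theorem}

The degree of the polynomial depends on $p$ and $\eps$. Our second algorithm handles all norms within a single polynomial time bound. It also serves as a subroutine of the first.

\begin{theorem}\label{thm:all}
There is a randomized polynomial-time algorithm that, given an arbitrary directed graph and $p\in[1,\infty]$, approximates $\ell_p$-Shortest Path within
$O\bigl(\min\{p,\log\ell\}\cdot\log^{9(1-1/p)}n\bigr)$.
In particular, it approximates Robust Shortest Path within $O(\log^9n\log\ell)$.
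\end{theorem}

\paragraph{Our results for $\ell_p$-Group ATSP and $\ell_p$-Group Steiner Tree}
In these problems we are also given groups $R_1,\dots,R_k\subseteq V$. We must touch every group, with a closed walk in a directed graph or with a tree in an undirected graph, respectively. The objective is again the $\ell_p$-norm of the total cost. The algorithms of~\cite{MOT} achieve the factor $O(p\log^{2-1/p}n\log k)$ in quasi-polynomial time.

\begin{theorem}\label{thm:group}
For every fixed real $p\ge1$ and $\eps>0$, there are randomized polynomial-time $O(\log^{1+\eps}n\log k)$-approximation algorithms for $\ell_p$-Group ATSP and $\ell_p$-Group Steiner Tree.
\end{theorem}

For $p>1$ and small $\eps$, this improves both the factor and the running time of~\cite{MOT}.

\paragraph{What remains open}
We do not recover the quasi-polynomial factors exactly. Theorem~\ref{thm:fixed} loses $\log^\eps n$. For $p=\infty$ we have $\log^9n\log\ell$ in place of $\log n\log\ell$, and we do not know whether the latter is attainable in polynomial time.

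\subsection{Related Works}
\paragraph{Group problems with scalar costs.}
The best polynomial-time factor for Group Steiner Tree has been $O(\log^2n\log k)$, due to Garg, Konjevod and Ravi~\cite{GKR} with the tree embeddings of~\cite{FRT}. Chekuri and P\'al~\cite{CP} achieve $O(\log^2k)$ in quasi-polynomial time. Halperin and Krauthgamer~\cite{HK} rule out $\log^{2-\eps}n$ unless NP has quasi-polynomial Las Vegas algorithms. Thus, as a function of $n$, the bound $O(\log^{2+\eps}n)$ given by Theorem~\ref{thm:group} has the optimal exponent up to $\eps$.

For Group ATSP, the best polynomial-time factor we are aware of is $2^{O(\sqrt{\log n\log\log n})}$. It follows by greedy covering from Rohwedder's algorithm for Submodular Orienteering~\cite{Roh}, which improved the factor $n^\eps$ of~\cite{RZ}. That algorithm also reduces the guessing in recursive greedy, using a partition of the graph into rooted subgraphs.

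\paragraph{Techniques that we build on.}
Our cut constraints extend the block constraints of~\cite{LXZ} to all vertex sets. The rounding uses a hierarchical decomposition in the style of R\"acke~\cite{Rac,BKR}, the cut-matching game~\cite{KRV} with a matrix-exponential cut player~\cite{OSVV,AK}, and Kac's moment formula (see~\cite{FP}). The recursion descends from those of Savitch~\cite{Sav} and of Chekuri and P\'al~\cite{CP}. Its prices are those of greedy $\ell_p$ load balancing~\cite{AAG}. Telescoping ratios of volumes, which bound its running time, are familiar from metric embeddings~\cite{FRT,BM}. Layering and check-in edges are taken from~\cite{MOT}, and the use of a counter to turn covering into packing from~\cite{BLR}.

\subsection{Technical Overview}
\paragraph{A polylogarithmic approximation.}
Suppose a path costs at most $1$ in some coordinate. Then its cost inside any vertex set $S$ is at most the number of times it enters $S$. We impose this inequality, for all $S$, on a fractional flow $x$.

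The obvious rounding walks randomly along $x$. Such a walk may diffuse and linger in a costly region, even though $x$ can be decomposed into paths that cross the region quickly. We therefore stir the flow. We split the graph hierarchically into well-linked clusters. On entering a cluster, the walk picks one of polylogarithmically many small perturbations of the current flow and keeps it until it leaves. The perturbations average to zero, and they are chosen so that the graph of (entry, exit) pairs of the cluster is an expander. This yields a Hardy-type inequality, which bounds all moments of the cost. The hierarchy has depth $O(\log n/\log\log n)$, so the walk has polynomially many states.

\paragraph{A near-optimal approximation.}
The quasi-polynomial algorithms guess vertices that split the optimal path, and spend $\log n$ bits on each level of recursion. We guess only a vertex that lies on a cheap detour around a short piece of the optimal path. The first algorithm tells us which vertices of a subproblem are worth considering; call this set its region. If the region has $N$ vertices and the detours cover $N'$ of them, then about $N/N'$ random guesses suffice.

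The key point is that a constant number of levels later, every region consists of such detour vertices. If we split where the detours are most plentiful, the ratios $N/N'$ telescope, and all levels together need $O(\log n)$ bits. The polylogarithmic loss of the first algorithm is paid only on very short pieces, where it is negligible.

\subsection{Paper Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:lp} presents the relaxation and derives Theorem~\ref{thm:all} from a rounding theorem, which is proved in Section~\ref{sec:round}. Section~\ref{sec:fixed} proves Theorem~\ref{thm:fixed}, and Section~\ref{sec:group} proves Theorem~\ref{thm:group}.

\section{Preliminaries and Notation}\label{sec:prelim}
Logarithms are binary. We assume that $\ell,k\ge2$ and that the input length is polynomial in $n$; otherwise, read $n$ as the input length. By adding isolated vertices, we may assume that $n$ exceeds any given constant. The algorithms succeed with high probability. We describe them in real arithmetic. Irrational numbers only guide their choices and may be computed to polynomially many bits.

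For path problems we assume that $G$ is a DAG, possibly with parallel edges. This loses nothing: take $n$ layers of copies of $V$, join consecutive layers by copies of the edges, and join consecutive copies of $t$ by free edges. Paths of the new graph are walks in $G$, and removing cycles from a walk increases no cost.

We write $\|\cdot\|$ for $\|\cdot\|_p$, and $c_i(P)$ for the $i$-th coordinate of $c(P)$. For $a\in\R^E$ and a path or edge set $F$, let $a(F)=\sum_{e\in F}a_e$. A path may consist of a single vertex.

\paragraph{Weights}
We allow additional scalar \emph{lengths} $y\in\R^E_{\ge0}$. The \emph{weight} of a path is
\[\omega_y(P)=y(P)+\|c(P)\|^p,\]
and $d_y(u,v)$ is the least weight of a $u$-$v$ path. We use two properties repeatedly.
\begin{itemize}
\item The weights of edge-disjoint subpaths of $Q$ sum to at most $\omega_y(Q)$.
\item A concatenation of $r$ paths, each of weight at most $\beta$, has weight at most $r^p\beta$.
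\end{itemize}
For $a,b\ge0$ and $p\ge1$ we have
\begin{equation}\label{eq:elem}
(a+b)^p\le a^p+2p\,a^{p-1}b+(3p)^pb^p .
\end{equation}
This follows from the mean value theorem if $b\le a/(2p)$, and from $a+b\le3pb$ otherwise.

\paragraph{Cuts}
The set $\delta^-(S)$ consists of the edges entering $S$, and $\partial S$ of the edges entering or leaving $S$. We use the Sparsest Cut algorithm of Arora, Lee and Naor, applied to product demands.

\begin{fact}[\cite{ALN}]\label{fact:aln}
Given an undirected capacitated graph with non-negative vertex weights $\pi$, one can find in randomized polynomial time a cut $(A,\bar A)$ for which the ratio of the capacity to $\min\{\pi(A),\pi(\bar A)\}$ is within $O(\sqrt{\log n}\log\log n)$ of the minimum.
\end{fact}

We also use the Golden--Thompson inequality: $\Tr e^{X+Y}\le\Tr(e^Xe^Y)$ for symmetric $X,Y$.

\section{Cut Relaxation for $\ell_p$-Shortest Path}\label{sec:lp}
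In this section and the next, we attach a dummy edge $e_s$ entering $s$ and a dummy edge $e_t$ leaving $t$. Their other ends lie outside $V$. They carry flow $1$ and have no cost. A unit flow $x$ is then conserved at every vertex of $V$, so $x(\partial S)=2x(\delta^-(S))$ for all $S\subseteq V$.

\begin{definition}
A vector $a\in[0,1]^E$ is \emph{light} for a unit flow $x$ if
\[\sum_{e:\,\head(e)\in S}a_ex_e\le x(\delta^-(S))\qquad\text{for all }S\subseteq V.\]
\end{definition}

\begin{theorem}\label{thm:round}
There is $K=O(\log^9n)$ with the following property. Given a unit $s$-$t$ flow $x$ in a DAG, we can construct in randomized polynomial time a sampler for a random $s$-$t$ path $P$ such that $\Pr(e\in P)=x_e$ for every edge $e$, and
\[\E[a(P)^r]\le r!\,K^{r-1}\,\E[a(P)]\qquad\text{for every light $a$ and every integer }r\ge1.\]
\end{theorem}

\paragraph{Relaxation}
Let $\mathcal T$ be the set of powers of two between the smallest positive cost entry and twice the sum of all entries. The non-negative variable $x_e^{i,\tau}$ means that the path uses $e$ and that its $i$-th cost is about $\tau\in\mathcal T$.
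\begin{align*}
\min\quad&\sum_ey_ex_e+\sum_{i,\tau}\tau^{p-1}\sum_ec_e(i)x_e^{i,\tau}\\
\text{subject to}\quad&x\text{ is a unit $s$-$t$ flow},\\
&\textstyle\sum_\tau x_e^{i,\tau}=x_e,\qquad x_e^{i,\tau}=0\text{ if }c_e(i)>\tau,\\
&\textstyle\sum_{e:\,\head(e)\in S}c_e(i)x_e^{i,\tau}\le\tau\,x(\delta^-(S))\qquad\text{for all }i,\tau,S.
\end{align*}
The last constraints can be separated by minimum cut computations. Given a path $Q$, assign coordinate $i$ to the scale $\tau_i\in[c_i(Q),2c_i(Q))$, or to any scale if $c_i(Q)=0$. This solution is feasible, so the optimum is at most $2^{p-1}d_y(s,t)$.

\begin{lemma}\label{lem:scales}
For non-negative numbers $(u_\tau)_{\tau\in\mathcal T}$, we have
$\bigl(\sum_\tau\tau u_\tau\bigr)^p\le(6p)^p\sum_\tau\tau^p(e^{u_\tau}-1)$.
\end{lemma}
\begin{proof}
Let $A^p$ be the last sum, and assume $A>0$. The scales $\tau>A$ contribute at most $A^{1-p}\sum_\tau\tau^pu_\tau\le A$ to $\sum\tau u_\tau$. For the scale $\tau\in(2^{-j-1}A,2^{-j}A]$ with $j\ge0$, we have $u_\tau\le\ln(1+(A/\tau)^p)\le(1+p(j+1))\ln2$. These scales contribute at most $(2+4p)A\ln2\le5pA$ in total.
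\end{proof}

\begin{corollary}\label{cor:conn}
Let $\Lambda=(24p)^pK^{p-1}$. Given $y\ge0$ and vertices $u,v$, we can find a $u$-$v$ path of weight at most $\Lambda\,d_y(u,v)$ in polynomial time, with failure probability $2^{-n}$.
\end{corollary}
\begin{proof}
Solve the relaxation with terminals $u,v$ and apply Theorem~\ref{thm:round} to $x$. The vectors $a_e^{i,\tau}=c_e(i)x_e^{i,\tau}/(\tau x_e)$ are light, and $c_i(P)=\sum_\tau\tau\,a^{i,\tau}(P)$. Summing the exponential series gives $\E[e^{a(P)/(2K)}-1]\le\E[a(P)]/K$ for every light $a$. Lemma~\ref{lem:scales} with $u_\tau=a^{i,\tau}(P)/(2K)$ now gives
\[
\E\|c(P)\|^p\le(12pK)^p\sum_{i,\tau}\tau^p\,\frac{\E[a^{i,\tau}(P)]}{K}
=(12p)^pK^{p-1}\sum_{i,\tau}\tau^{p-1}\sum_ec_e(i)x_e^{i,\tau}.
\]
Also $\E[y(P)]=\sum_ey_ex_e$. Hence $\E[\omega_y(P)]\le\frac12\Lambda\,d_y(u,v)$. By Markov's inequality, it suffices to repeat $O(n)$ times and keep the best path.
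\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
For $p\le\log\ell$, take $y=0$ in Corollary~\ref{cor:conn}. The factor is $\Lambda^{1/p}=24pK^{1-1/p}$. For larger $p$, use the exponent $\log\ell$ instead; this changes the norm by a factor of at most $2$.
\end{proof}

\section{Rounding the Cut Relaxation}\label{sec:round}
We now prove Theorem~\ref{thm:round}. Delete all edges with $x_e=0$ and all isolated vertices. In this section,
\[
B=\lceil\sqrt{\log n}\,\rceil,\qquad h=\lceil\log_Bn\rceil,\qquad\eta=\frac1{2h},\qquad\alpha=\Theta\Bigl(\frac1{\log^{3/2}n\,\log\log n}\Bigr),
\]
with a small enough constant in $\alpha$.

\subsection{Hierarchical Decomposition}
For $A\subseteq C$, let $\pi_C(A)=x(\partial C\cap\partial A)$. We call $C$ \emph{linked} if, for every $A\subseteq C$, the edges between $A$ and $C\setminus A$ (in both directions) carry flow at least $\alpha\min\{\pi_C(A),\pi_C(C\setminus A)\}$. The set $V$ is linked, since $\partial V=\{e_s,e_t\}$.

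\begin{lemma}\label{lem:decomp}
Every $C\subseteq V$ can be partitioned in randomized polynomial time into linked sets of size at most $\lceil|C|/B\rceil$, so that every union $S$ of parts satisfies
\begin{equation}\label{eq:cond}
\sum_{\text{parts }C'\subseteq S}x(\partial C')\le2B\,x(\partial S).
\end{equation}
\end{lemma}
\begin{proof}
We first partition any $S\subseteq C$ into linked sets of the required size with total boundary at most $2B\,x(\partial S)$. Cut $S$ into at most $B$ pieces of that size, consecutive in a topological order. A piece receives flow only from outside $S$ and from the union of the earlier pieces. That union receives flow only from outside $S$. By conservation, each piece has boundary at most $x(\partial S)$.

Next, as long as Fact~\ref{fact:aln} finds in some piece $S'$ a cut of ratio at most $1/(4\log n)$ with respect to $\pi_{S'}$, split $S'$ along it. The final pieces are linked. To bound their boundary, put $\beta=1/\log n$ and consider the potential $\sum_{S'}x(\partial S')|S'|^\beta$. Suppose we split $S'$ into $A$ and $\bar A$ with $|A|\le|S'|/2$. The cut has capacity $\gamma\le\beta\pi_{S'}(A)/4$, so the two new terms sum to at most
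\[
|S'|^\beta\bigl(2^{-\beta}\pi_{S'}(A)+2\gamma+\pi_{S'}(\bar A)\bigr)\le|S'|^\beta x(\partial S').
\]
The potential does not increase, and $1\le|S'|^\beta\le2$. So the total boundary at most doubles.

To obtain \eqref{eq:cond} for all unions, let $S_0=C$. Given $S_i\neq\varnothing$, partition it as above. For a union $S$ of these parts, let $w_i(S)$ be the sum of their boundaries. Choose a union $S_{i+1}$ maximizing $w_i(S)-2B\,x(\partial S)$, which is a minimum cut problem. Choose $S_{i+1}=\varnothing$ if the maximum is $0$. The value of $S_i$ is at most $0$, so $S_{i+1}\subsetneq S_i$. Keep the parts outside $S_{i+1}$ and continue with $S_{i+1}$.

Let $S$ be a union of final parts, and let $T_i=S\cap(S_i\setminus S_{i+1})$. By the maximality of $S_{i+1}$ and the submodularity of cuts,
\[
\frac{w_i(T_i)}{2B}\le x(\partial(T_i\cup S_{i+1}))-x(\partial S_{i+1})\le x(\partial(S\cap S_i))-x(\partial(S\cap S_{i+1})).
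\]
Summing over $i$ gives \eqref{eq:cond}.
\end{proof}

Applying the lemma recursively for $h$ levels, starting from $V$, we get a tree of linked \emph{clusters}. All clusters at depth $h$ are singletons. A singleton at a smaller depth has itself as its only child.

\subsection{Algorithm}
A \emph{flow on $C$} is a vector $f$, indexed by the edges with an end in $C$, that is conserved at every vertex of $C$. A \emph{gadget} for a positive flow $f$ on $C$ is a DAG with flows on its arcs and with nodes labelled by these edges, such that:
\begin{itemize}
\item every arc leads from an edge entering some $v\in C$ to an edge leaving the same $v$;
\item each $e\in\partial C$ labels exactly one node, its \emph{port}, which is a source if $e$ enters $C$ and a sink otherwise;
\item flow is conserved at all other nodes, and the nodes labelled $e$ carry total flow $f_e$.
\end{itemize}
The \emph{walk} on a gadget leaves each node along an arc chosen in proportion to its flow. The \emph{kernel} $M(e,e')$ is $f_e$ times the probability that the walk from the source port $e$ ends at the sink port $e'$. Both marginals of $M$ are given by $f$. For $\psi\in\R^{\partial C}$, let $\bar\psi$ be its $x$-weighted mean, and define
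\[
\En_M(\psi)=\sum_{e,e'}M(e,e')(\psi_e-\psi_{e'})^2,\qquad\Var(\psi)=\sum_{e\in\partial C}x_e(\psi_e-\bar\psi)^2 .
\]
A \emph{tilt} is a signed flow $g$ on $C$ with $|g_e|\le\eta x_e$ for all $e$. Algorithm~\ref{alg:build} uses $N=\log^{O(1)}n$ tilts per call; they are specified in Lemma~\ref{lem:expand}.

\begin{algorithm}[ht]
\caption{\textsc{Build}$(C,f)$, for a cluster $C$ at depth $j$}\label{alg:build}
\begin{algorithmic}[1]
\If{$j=h$, so that $C=\{v\}$}
\State \Return the gadget with an arc of flow $f_ef_{e'}/f(\delta^-(v))$ for all $e$ entering and $e'$ leaving $v$
\EndIf
\For{$r=1,\dots,N$}
\State Choose a tilt $g^r$.
\For{$f'\in\{f+g^r,f-g^r\}$}
\State Call \textsc{Build}$(C',f')$ for every child $C'$ of $C$.
\State Identify the two ports of each edge between children. The result is a \emph{branch}.
\EndFor
\EndFor
\State Scale the $2N$ branches by $1/(2N)$ and, for each $e\in\partial C$, identify their ports labelled $e$.
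\State \Return the resulting gadget
\end{algorithmic}
\end{algorithm}

We run \textsc{Build}$(V,x)$. At depth $j$ we have $|f-x|\le j\eta x$, so always $x/2\le f\le3x/2$. Each branch is a gadget for its flow $f'$. The output is a gadget for $f$, and its kernel is the average of the branch kernels. The number of calls is $O(n(2N)^h)=n^{O(1)}$.

\begin{lemma}\label{lem:tilt}
Given $\xi\in\R^{\partial C}$, we can compute a tilt $g$ with the following property. If $M^+$ and $M^-$ are the kernels of any gadgets for $f+g$ and $f-g$, and $M=(M^++M^-)/2$, then $\En_M(\xi)\ge\frac13(\eta\alpha)^2\Var(\xi)$.
\end{lemma}
\begin{proof}
Shift $\xi$ so that $0$ is an $x$-weighted median. Then there are $\sigma_e\in[-1,1]$ with $\sigma_e\xi_e=|\xi_e|$ and $\sum_{e\in\partial C}x_e\sigma_e=0$. Set $g_e=\eta\alpha x_e\sigma_e$ on edges entering $C$ and $g_e=-\eta\alpha x_e\sigma_e$ on edges leaving $C$. The excess that this creates in a set $A\subseteq C$ is at most $\eta\alpha\min\{\pi_C(A),\pi_C(C\setminus A)\}$ in absolute value. Since $C$ is linked, the max-flow min-cut theorem for undirected capacities $\eta x$ extends $g$ to a tilt.

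Let $\phi_e=\xi_e|\xi_e|$ and $A=\sum_{e\in\partial C}x_e\xi_e^2\ge\Var(\xi)$. The marginals of $(M^+-M^-)/2$ are given by $g$, so
\[
\sum_{e,e'}M(e,e')|\phi_e-\phi_{e'}|\ge\sum_{e,e'}\frac{M^+(e,e')-M^-(e,e')}2(\phi_e-\phi_{e'})=\eta\alpha\sum_{e\in\partial C}x_e\sigma_e\phi_e=\eta\alpha A .
\]
We have $|\phi_e-\phi_{e'}|\le|\xi_e-\xi_{e'}|(|\xi_e|+|\xi_{e'}|)$, and the marginals of $M$ are at most $3x/2$. By Cauchy--Schwarz, the left side is at most $\sqrt{3A\,\En_M(\xi)}$.
\end{proof}

\begin{lemma}\label{lem:expand}
For some $\lambda=\Omega((\eta\alpha)^2/\log n)$ and $N=O(\log n/\lambda)$, the tilts can be chosen in expected polynomial time so that the kernel $M$ returned by every call satisfies $\En_M(\psi)\ge\lambda\Var(\psi)$ for all $\psi$.
\end{lemma}
\begin{proof}
At depth $h$, the entry and the exit are independent under $M$. Hence $\En_M(\psi)\ge\min_{z}\sum_ef_e(\psi_e-z)^2\ge\Var(\psi)/2$.

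Consider a call at a smaller depth. Let $X=\mathrm{diag}(x_e)_{e\in\partial C}$, and let $M_r$ be the average kernel of the two branches of round $r$. Define the symmetric matrix $L_r$ by
$\En_{M_r}(\psi)=3\,\psi^\top X^{1/2}L_rX^{1/2}\psi$.
Then $0\preceq L_r\preceq I$ and $L_rX^{1/2}\mathbf 1=0$. We regard all $L_r$ as operators on the orthogonal complement of $X^{1/2}\mathbf1$.

In round $r$, put $W_r=\exp(-\sum_{i<r}L_i)$. Draw $\xi=X^{-1/2}W_r^{1/2}\zeta$, where $\zeta$ is a standard Gaussian vector in that complement. Redraw until
\[
\Var(\xi)\ge\tfrac12\Tr W_r\qquad\text{and}\qquad(\xi_e-\xi_{e'})^2\le O(\log n)\,\E_\zeta(\xi_e-\xi_{e'})^2\quad\text{for all }e,e'.
\]
Since $\Var(\xi)=\zeta^\top W_r\zeta$, the first condition has probability at least $1/12$ by the Paley--Zygmund inequality. The second fails with probability at most $1/24$ by the Gaussian tail bound. Let $g^r$ be the tilt that Lemma~\ref{lem:tilt} gives for $\xi$. Whatever the recursive calls return,
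\[
\tfrac16(\eta\alpha)^2\Tr W_r\le\En_{M_r}(\xi)\le O(\log n)\Tr(W_rL_r).
\]
Thus $\Tr(W_rL_r)\ge\gamma\Tr W_r$ for some $\gamma=\Omega((\eta\alpha)^2/\log n)$. By Golden--Thompson and $e^{-L_r}\preceq I-L_r/2$, we get $\Tr W_{r+1}\le e^{-\gamma/2}\Tr W_r$. Take $N=\lceil4\ln(|E|+2)/\gamma\rceil$. The least eigenvalue of $\sum_{r\le N}L_r$ is then at least $\gamma N/2-\ln|\partial C|\ge\gamma N/4$. As $M$ is the average of the $M_r$, the claim holds with $\lambda=3\gamma/4$.
\end{proof}

\subsection{Analysis}
Let $Z_0,Z_1,\dots$ be the walk on the final gadget, started at $e_s$. Its labels form an $s$-$t$ path $P$. The probability $\pi(z)$ of visiting a node $z$ is the flow through $z$, so $\Pr(e\in P)=x_e$.

Fix a light $a$, and let $a(z)$ be its value on the label of $z$ (zero for dummy edges). The \emph{potential} of a function $b\ge0$ on the nodes is $\psi(z)=\E[\sum_{i'\ge i}b(Z_{i'})\mid Z_i=z]$.

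\begin{lemma}\label{lem:hardy}
There is $K_0=O(h^2B^2/\lambda)$ such that every $b\ge0$ and its potential $\psi$ satisfy
\[\sum_z\pi(z)a(z)\psi(z)^2\le K_0\Theta,\qquad\text{where }\Theta=\E\Bigl[\Bigl(\sum_ib(Z_i)\Bigr)^2\Bigr].\]
\end{lemma}
\begin{proof}
Let $\nu$ be a call at depth $j$, with cluster $C_\nu$ and kernel $M_\nu$. Its gadget appears in the final gadget scaled by $w_j=(2N)^{-j}$. Restricting $\psi$ to its ports gives a vector $\psi^\nu\in\R^{\partial C_\nu}$. Let $\bar\psi^\nu$ be the mean of this vector, and let $V_\nu=\Var(\psi^\nu)$.

\emph{Variation within a call.} Fix $j$. The walk is a sequence of crossings of depth-$j$ gadgets. These are separated by the stopping times $i_0<i_1<\cdots$ at which the walk is at a port of such a gadget. Therefore
\[
w_j\sum_{\nu\text{ at depth }j}\En_{M_\nu}(\psi^\nu)=\E\sum_r\bigl(\psi(Z_{i_r})-\psi(Z_{i_{r+1}})\bigr)^2 .
\]
The process $Y_i=\psi(Z_i)+\sum_{i'<i}b(Z_{i'})$ is the Doob martingale of $\sum_ib(Z_i)$. Each difference on the right is an increment of $-Y$ plus the sum of $b$ over the crossing. For each of these two parts, the expected sum of squares is at most $\Theta$: for the first by orthogonality, and for the second since $b\ge0$. Lemma~\ref{lem:expand} now gives
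\begin{equation}\label{eq:within}
w_j\sum_{\nu\text{ at depth }j}V_\nu\le4\Theta/\lambda .
\end{equation}

\emph{From a call to its children.} Fix a branch of a call $\nu$, and let $\nu'$ range over the calls in this branch. Define $\Delta(v)=\Delta_{\nu'}=\bar\psi^{\nu'}-\bar\psi^\nu$ for $v\in C_{\nu'}$, and $\Delta(v)=0$ outside $C_\nu$. Put $\Sigma=\sum_{\nu'}x(\partial C_{\nu'})\Delta_{\nu'}^2$. Apply \eqref{eq:cond} to the level sets of $\Delta^2$, integrate, and use Cauchy--Schwarz:
\[
\Sigma\le2B\sum_{e=(u,v)}x_e|\Delta(u)^2-\Delta(v)^2|\le2B\sqrt{2\Sigma}\,\Bigl(\sum_{e=(u,v)}x_e(\Delta(u)-\Delta(v))^2\Bigr)^{1/2}.
\]
An edge $e$ with a nonzero term in the last sum lies between two children, or lies in $\partial C_\nu$. In both cases $\Delta(u)-\Delta(v)$ is the difference of the means of two calls that share the port of $e$. Comparing both means with the value of $\psi$ at this port bounds the last sum by $2(V_\nu+\sum_{\nu'}V_{\nu'})$. So $\Sigma\le16B^2(V_\nu+\sum_{\nu'}V_{\nu'})$. Sum over the $2N$ branches of all calls at depth $j-1$ and use \eqref{eq:within}:
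\begin{equation}\label{eq:between}
w_j\sum_{\nu'\text{ at depth }j}x(\partial C_{\nu'})\Delta_{\nu'}^2\le128B^2\Theta/\lambda .
\end{equation}

\emph{Summing over the levels.} Consider the pairs $(\nu,e)$ where $\nu$ is a call at depth $h$ and $e$ enters $C_\nu$. Give each pair mass $w_ha_ex_e$. Since $f\le3x/2$, the sum in the lemma is at most $3/2$ times the squared $L^2$-norm of the function $(\nu,e)\mapsto\psi^\nu_e$. If $\nu_0,\dots,\nu_h=\nu$ are the ancestors of $\nu$, then
\[
\psi^\nu_e=(\psi^\nu_e-\bar\psi^\nu)+\sum_{j=1}^h\Delta_{\nu_j}+\bar\psi^{\nu_0}.
\]
The first term has squared norm at most $4\Theta/\lambda$, by \eqref{eq:within} and $a_e\le1$. By lightness, the pairs below a call $\nu'$ at depth $j$ have total mass at most $w_jx(\delta^-(C_{\nu'}))$. Hence \eqref{eq:between} bounds the squared norm of each middle term. Finally, the total mass is at most $1$, and $0\le\bar\psi^{\nu_0}\le\psi(Z_0)\le\sqrt\Theta$. The triangle inequality completes the proof.
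\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Define $\langle\phi,\phi'\rangle=\sum_z\pi(z)a(z)\phi(z)\phi'(z)$, with seminorm $|\cdot|$. For $\phi\ge0$, let $T\phi$ be the potential of $b=a\phi$. By the Markov property,
\[\Theta\le2\,\E\sum_{i\le i'}b(Z_i)b(Z_{i'})=2\langle\phi,T\phi\rangle.\]
Lemma~\ref{lem:hardy} gives $|T\phi|^2\le2K_0|\phi|\,|T\phi|$, that is, $|T\phi|\le2K_0|\phi|$. Using the Markov property again,
\[
\E[a(P)^r]\le r!\,\E\sum_{i_1\le\dots\le i_r}a(Z_{i_1})\cdots a(Z_{i_r})=r!\,\langle1,T^{r-1}1\rangle\le r!\,(2K_0)^{r-1}\langle1,1\rangle .
\]
Here $\langle1,1\rangle=\E[a(P)]$, and $K=2K_0=O(h^4B^2\alpha^{-2}\log n)=O(\log^9n)$.
\end{proof}

\section{A Near-Optimal Algorithm for Fixed $p$}\label{sec:fixed}
From now on, hidden constants may depend on $p$ and $\eps$, and $H=\log^{1+\eps}n$. We prove the following statement, which loses only a constant factor on the lengths.

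\begin{theorem}\label{thm:lagr}
Fix $p>1$ and $\eps>0$. Given a DAG with costs $c$ and lengths $y\ge0$, we can find in randomized polynomial time an $s$-$t$ path $P$ with
\[y(P)+H^{1-p}\|c(P)\|^p=O(d_y(s,t)).\]
\end{theorem}

Taking $y=0$ gives Theorem~\ref{thm:fixed}, since the case $p=1$ is the ordinary shortest path problem. We assume $p\ge2$ until Section~\ref{sec:small}, and put $q=p/(p-1)$.

A \emph{connector} is a path computed by Corollary~\ref{cor:conn}. We denote its weight by $\tilde d_y(u,v)$, so that $d_y\le\tilde d_y\le\Lambda d_y$ with $\Lambda=\log^{O(1)}n$. Let $P^*$ be an $s$-$t$ path of least weight. If this weight is $0$, the connector is optimal. Otherwise, by trying $O(\log\Lambda)$ values, we may assume that we know $\beta_0\in[2\omega_y(P^*),4\omega_y(P^*)]$. Add $\beta_0/(2n)$ to every length. Now $\omega_y(P^*)\le\beta_0$, and every edge has weight at least $\beta_0/(2n)$.

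\paragraph{Parameters}
The symbols $h$ and $B$ take new values in this section. Let $\theta=\log^{-\eps}n$ and $\beta_j=\theta^j\beta_0$ for $j\in\mathbb Z$. Let $h=O(\log n/\log\log n)$ be the least integer with $\beta_h<\beta_0/(2n)$. Set
\begin{gather*}
\rho=\log^{-2}n,\qquad\mu=\frac1{2h(12p)^p},\qquad L=2\lfloor\log\log2n\rfloor+2,\\
B=(L+3)(1+2/\theta)+2,\qquad T=\lceil B\log^3n\rceil .
\end{gather*}
Note that $hB=O(H)$. For a suitable integer constant $\kappa\ge2$ and large $n$,
\begin{equation}\label{eq:par}
4^{p+2}\Lambda\theta^{(\kappa-1)/p}\le\rho,\qquad3^p\theta\le1,\qquad(L+1)\theta\le\tfrac14,\qquad(L+1)\rho\le\tfrac1{2h}.
\end{equation}

\subsection{Plans}
A \emph{plan} from $a$ to $b$ is either an $a$-$b$ path or a list of $T$ routes from $a$ to $b$. A \emph{route} is a sequence of at most $B$ plans, each starting where the previous one ends. To sample a path from a list, choose one of its routes uniformly, sample the plans of that route independently, and concatenate the results.

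For a plan or route $\Pi$, let $m(\Pi)$ and $y(\Pi)$ be the expected cost vector and the expected length. Define $\Gamma$ recursively. For a path, $\Gamma(\Pi)=\|m(\Pi)\|^p$. For a route, $\Gamma$ is the sum of its values on the plans of the route. For a list,
\[\Gamma(S_1,\dots,S_T)=\|m(S_1,\dots,S_T)\|^p+\frac1T\sum_t\Gamma(S_t).\]
The \emph{value} is $\val_y(\Pi)=y(\Pi)+\mu\Gamma(\Pi)$. It is additive along a route, and for a path it is at most the weight.

\begin{lemma}\label{lem:moment}
If $P$ is sampled from a list $\Pi$ in which lists are nested at most $h$ deep, then $\E\|c(P)\|^p\le(2p^2B)^{p-1}h^{p-2}\,\Gamma(\Pi)$.
\end{lemma}
\begin{proof}
Fix a coordinate, and let $m$ refer to this coordinate. Sample in depth-first order. Let $X_1,X_2,\dots$ be the costs of the paths reached, let $A_i=X_1+\dots+X_i$, and let $X$ be the total. Let $Z_i$ be the expectation of $X_i+X_{i+1}+\cdots$ given the choices made until the $i$-th path is reached. By convexity,
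\[
X^p\le p\sum_{i'}X_{i'}A_{i'}^{p-1}\le p^2\sum_iX_iA_i^{p-2}\sum_{i'\ge i}X_{i'} .
\]
In expectation we may replace the inner sum by $Z_i$. Distinguishing whether $Z_i\le A_i/(2p^2)$, we see that $A_i^{p-2}Z_i\le A_i^{p-1}/(2p^2)+(2p^2)^{p-2}Z_i^{p-1}$. Since $\sum_iX_iA_i^{p-1}\le X^p$, it follows that
\[\E X^p\le(2p^2)^{p-1}\,\E\sum_iX_iZ_i^{p-1}.\]
The $i$-th path lies inside at most $h$ chosen routes $S$, and $Z_i$ is at most the sum of $m(S)$ over them. Given that $S$ is chosen, the paths inside it have expected total cost $m(S)$. Hence
\[
\E\sum_iX_iZ_i^{p-1}\le h^{p-2}\sum_S\Pr(S\text{ is chosen})\,m(S)^p\le h^{p-2}B^{p-1}\sum_{\Pi'}\Pr(\Pi'\text{ is used})\,m(\Pi')^p,
\]
where $\Pi'$ ranges over the plans occurring in $\Pi$. Added over all coordinates, the last sum is at most $\Gamma(\Pi)$.
\end{proof}

\subsection{Algorithm}
Algorithm~\ref{alg:solve} receives a level $j$ and a \emph{credit} $\chi\ge1$, which limits the amount of guessing. Powers of vectors are taken coordinatewise.

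\begin{algorithm}[ht]
\caption{\textsc{Solve}$(a,b,y,j,\chi)$}\label{alg:solve}
\begin{algorithmic}[1]
\State If there is no $a$-$b$ path, return nothing. If $j=h$, return the connector from $a$ to $b$.
\State Compute the \emph{region} $U=\{w:\tilde d_y(a,w)\le\beta_{j-\kappa}\text{ and }\tilde d_y(w,b)\le\beta_{j-\kappa}\}$. Let $z_0=0$.
\For{$t=1,\dots,T$}
\State Let $\gamma_t=4p\mu\,z_{t-1}^{p-1}$ and $y'_e=y_e+\langle\gamma_t,c_e\rangle$ for all $e$.
\State Give the vertices of $U$ the ranks $1,\dots,|U|$ in a uniformly random order.
\ForAll{$w,w'\in U$ with $\chi':=\chi/\max\{\rank w,\rank w'\}\ge1$}
\State Call \textsc{Solve}$(w,w',y',j+1,\chi')$.
\EndFor
\State Among the routes from $a$ to $b$ made of these plans, single edges and connectors for $y'$,
\Statex\hspace{\algorithmicindent}let $S_t$ be one with the least $\val_{y'}$. Let $z_t=z_{t-1}+m(S_t)/T$.
\EndFor
\State \Return the list $(S_1,\dots,S_T)$
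\end{algorithmic}
\end{algorithm}

The route $S_t$ is found by a shortest path computation with at most $B$ hops. We start with the two terminals, level $0$, and credit
\[\chi_0=(4\log^2n)^h\,n^{4\kappa+2}=n^{O(1)}.\]
Fewer than $2i$ pairs have maximum rank $i$, and $\sum_i2i\cdot i^{-3}<4$. By induction, a call at level $j$ with credit $\chi$ leads to at most $(5T)^{h-j}\chi^3$ calls. Since $(5T)^h=n^{O(1)}$, the running time is polynomial. With high probability all connectors meet their guarantee, and we assume that they do.

\subsection{The Credit Suffices}
A subpath $W$ of $P^*$ from $u$ to $v$ is a \emph{$(y,i)$-window} if $\omega_y(W)\le\beta_i$. Its \emph{detour set} is
\[D_{y,i}(W)=\{w:d_y(u,w)\le\beta_i\text{ and }d_y(w,v)\le\beta_i\}.\]
This set contains the vertices of $W$. If $W$ is a single vertex, then $|D_{y,i}(W)|=1$, because $G$ is acyclic. Increasing $y$ can only shrink detour sets and the family of windows.

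\begin{definition}
A call \textsc{Solve}$(a,b,y,j,\chi)$ is \emph{anchored} by three consecutive subpaths $W^-,Q,W^+$ of $P^*$ if $\omega_y(Q)\le\beta_j$, both $W^-$ and $W^+$ are $(y,j+\kappa-1)$-windows, $a\in D_{y,j+\kappa-1}(W^-)$, and $b\in D_{y,j+\kappa-1}(W^+)$. We call $Q$ the \emph{core} and $\bar Q=W^-QW^+$ the \emph{hull}.
\end{definition}

The first call is anchored with $Q=P^*$ and single-vertex windows.

\begin{lemma}\label{lem:region}
Consider an anchored call at level $j<h$, with region $U$.
\begin{enumerate}
\item The hull $\bar Q$ is a $(y,j-\kappa-1)$-window, and $U\subseteq D_{y,j-\kappa-1}(\bar Q)$.
\item If $y'\ge y$ and $W\subseteq Q$ is a $(y',j+\kappa)$-window, then $D_{y',j+\kappa}(W)\subseteq U$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. The hull has weight at most $3^p\beta_j\le\beta_{j-\kappa-1}$. Any $w\in U$ is reached from the start of $\bar Q$ through $a$, with weight at most $2^p\beta_{j-\kappa}\le\beta_{j-\kappa-1}$. Symmetrically, $w$ reaches the end of $\bar Q$ through $b$.

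2. Let $w$ be in the detour set. Go from $a$ to the start of $Q$, along $Q$ to the start of $W$, and then to $w$. Each of the three parts has $y$-weight at most $\beta_j$. By \eqref{eq:par}, $\tilde d_y(a,w)\le3^p\Lambda\beta_j\le\beta_{j-\kappa}$. The bound on $\tilde d_y(w,b)$ is symmetric.
\end{proof}

Fix an iteration of an anchored call, with lengths $y'$. Within this iteration, a \emph{window} means a $(y',j+\kappa)$-window contained in $Q$, and $D(W)$ is its detour set. The \emph{class} of $W$ is $\lfloor\log\log(2|U|/|D(W)|)\rfloor$. By Lemma~\ref{lem:region}, there are at most $L/2$ classes.

\begin{lemma}\label{lem:select}
Every subpath $J$ of $Q$ can be written as $W_0G_1W_1\cdots G_rW_r$ with $0\le r\le L$, where the $W_i$ are windows, and the class of every window contained in a gap $G_i$ is at least the classes of $W_{i-1}$ and $W_i$.
\end{lemma}
\begin{proof}
Start with a window of least class in $J$, and extend to the right. Suppose the current window $W$ does not end at the last vertex of $J$. Call a window in $J$ a candidate if it starts at or after the end of $W$ and ends strictly after the end of $W$. The last vertex of $J$ is a candidate. Let $W'$ be a candidate of least class, and among these, one that ends last.

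Every candidate of the next step is a candidate now and ends after $W'$. So its class is strictly larger than that of $W'$. Hence there are at most $L/2$ steps, and the class of $W'$ is at least that of $W$. A window in the gap between $W$ and $W'$ is a candidate or a single vertex, and single vertices have the largest possible class. So its class is at least that of $W'$. Extend to the left in the same way.
\end{proof}

\paragraph{Designated calls}
Cut $Q$ into \emph{segments} as follows. Take a maximal prefix of $y'$-weight at most $\beta_{j+1}$, skip the next edge, and repeat. A segment together with the edge after it has weight more than $\beta_{j+1}$. So the number of segments is
\begin{equation}\label{eq:segments}
g\le1+\omega_{y'}(Q)/\beta_{j+1}.
\end{equation}
Apply Lemma~\ref{lem:select} to each segment, and let the \emph{hub} $w_i$ be the vertex of least rank in $D(W_i)$. The call with endpoints $w_{i-1},w_i$ is anchored by $W_{i-1},G_i,W_i$. We call it, together with this anchoring, a \emph{designated child}. The first call is \emph{designated}, and so are the designated children of designated calls.

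The at most $n^2$ sets $D(W)$ are determined before the ranks are drawn. Such a set contains no vertex of rank at most $2\log^2n\cdot|U|/|D(W)|$ with probability at most $e^{-\log^2n}$. By a union bound over the polynomially many iterations, we may assume that this never happens.

\begin{lemma}\label{lem:credit}
Every designated call has credit at least $1$, and so is actually made.
\end{lemma}
\begin{proof}
Consider a chain of designated calls at levels $0,\dots,r$, of which the first $r$ are made. Denote their lengths, cores and regions by $y_j$, $Q_j$ and $U_j$. The lengths increase along the chain, and $\bar Q_{j+1}\subseteq Q_j$. For $j<r$, let $N_j\geq1$ be the largest size of $D_{y_{j+1},j+\kappa}(W)$ over the $(y_{j+1},j+\kappa)$-windows $W\subseteq Q_{j+1}$.

Let $W$ be one of the two windows next to the gap $Q_{j+1}$. By Lemma~\ref{lem:select} and the definition of classes, $2|U_j|/|D(W)|\le(2|U_j|/N_j)^2$. So the step from level $j$ to level $j+1$ divides the credit by at most $4\log^2n\cdot(|U_j|/N_j)^2$.

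Now suppose that $i=j+2\kappa+1$ is less than $r$. By part~1 of Lemma~\ref{lem:region}, $\bar Q_i$ is a $(y_i,j+\kappa)$-window whose detour set contains $U_i$. As $y_i\ge y_{j+1}$ and $\bar Q_i\subseteq Q_{j+1}$, we get $N_j\ge|U_i|$. Therefore the product telescopes:
\[\prod_{j<r}\frac{|U_j|}{N_j}\le n^{2\kappa+1}.\]
In total, the credit is divided by at most $\chi_0$.
\end{proof}

\subsection{The Value of the Plan}
\begin{lemma}\label{lem:value}
A designated call at level $j$ with core $Q$ returns a plan $\Pi$ with
\[\val_y(\Pi)\le(2-j/h)\,\omega_y(Q)+\rho\beta_j .\]
\end{lemma}
\begin{proof}
We use downward induction on $j$. Every edge has weight more than $\beta_h$. So at level $h$ the anchoring forces $a=b$, and the value is $0$. Let $j<h$, and write $\beta=\beta_j$.

\emph{One iteration.} Consider an iteration $t$ in which
\begin{equation}\label{eq:price}
\|\gamma_t\|_q\le\beta^{1/q}.
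\end{equation}
By H\"older's inequality, every path $Q'$ satisfies $\omega_{y'}(Q')\le\omega_y(Q')+\beta^{1/q}\omega_y(Q')^{1/p}$. In particular $\omega_{y'}(Q)\le2\beta$, so $g\le1+2/\theta$ by \eqref{eq:segments}. Likewise, the $y'$-distances from $a$ to the start of $Q$ and from the end of $Q$ to $b$ are at most $2\beta\theta^{(\kappa-1)/p}$.

We compare $S_t$ with the following route.
\begin{itemize}
\item It begins with the connector from $a$ to the start of $Q$, and ends with the connector from the end of $Q$ to $b$. By \eqref{eq:par}, these have total value at most $\rho\beta/4$.
\item In each segment, it takes the connector to the first hub, the plans of the designated children, and the connector from the last hub to the end of the segment. The two connectors have total value at most $2\Lambda\beta_{j+\kappa}\le\rho\beta_{j+1}$.
\item Between segments, it uses the skipped edges.
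\end{itemize}
This route has at most $g(L+3)+2\le B$ plans, and they are all available by Lemma~\ref{lem:credit}. The gaps and the skipped edges are edge-disjoint subpaths of $Q$. The induction hypothesis, \eqref{eq:par} and \eqref{eq:segments} give
\begin{align}
\val_{y'}(S_t)&\le\Bigl(2-\frac{j+1}h\Bigr)\omega_{y'}(Q)+g(L+1)\rho\beta_{j+1}+\frac{\rho\beta}4\notag\\
&\le\Bigl(2-\frac jh-\frac1{2h}\Bigr)\omega_{y'}(Q)+\frac{\rho\beta}2.\label{eq:iter}
\end{align}
This is at most $5\beta$. Hence $\mu\|m(S_t)\|^p\le B^{p-1}\mu\Gamma(S_t)\le5B^{p-1}\beta$. By \eqref{eq:elem} and the choice of $T$,
\begin{equation}\label{eq:step}
2\mu\bigl(\|z_t\|^p-\|z_{t-1}\|^p\bigr)\le\frac{\langle\gamma_t,m(S_t)\rangle}T+\frac{10(3p)^pB^{p-1}\beta}{T^p}\le\frac{\langle\gamma_t,m(S_t)\rangle+\rho\beta/2}{T}.
\end{equation}

\emph{All iterations.} Suppose that \eqref{eq:price} holds for all $t\le r$; it holds for $t=1$ since $\gamma_1=0$. We have $\val_{y'}(S_t)=\val_y(S_t)+\langle\gamma_t,m(S_t)\rangle$ and $\omega_{y'}(Q)=\omega_y(Q)+\langle\gamma_t,c(Q)\rangle$. Adding \eqref{eq:step} over $t\le r$ and using \eqref{eq:iter}, we get
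\[
2\mu\|z_r\|^p+\frac1T\sum_{t\le r}\val_y(S_t)\le\Bigl(2-\frac jh-\frac1{2h}\Bigr)\omega_y(Q)+2\max_{t\le r}\langle\gamma_t,c(Q)\rangle+\rho\beta .
\]
The vectors $z_t$ increase with $t$, so
\[
2\langle\gamma_t,c(Q)\rangle\le8p\mu\|z_r\|^{p-1}\|c(Q)\|\le\mu\|z_r\|^p+\mu(8p)^p\|c(Q)\|^p\le\mu\|z_r\|^p+\frac{\omega_y(Q)}{2h}.
\]
Consequently,
\begin{equation}\label{eq:final}
\mu\|z_r\|^p+\frac1T\sum_{t\le r}\val_y(S_t)\le\Bigl(2-\frac jh\Bigr)\omega_y(Q)+\rho\beta\le3\beta .
\end{equation}
It follows that $\|\gamma_{r+1}\|_q=4p\mu\|z_r\|^{p-1}\le12p\,\mu^{1/p}\beta^{1/q}\le\beta^{1/q}$. So \eqref{eq:price} holds in every iteration. For $r=T$ we have $z_T=m(\Pi)$, and the left side of \eqref{eq:final} is $\val_y(\Pi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lagr} for $p\ge2$]
The first call returns a plan with $y(\Pi)+\mu\Gamma(\Pi)\le3\beta_0$. Since $1/\mu=O(h)$ and $hB=O(H)$, Lemma~\ref{lem:moment} gives $\E\|c(P)\|^p=O(H^{p-1}\beta_0)$ for a sampled path $P$. Also $\E[y(P)]\le3\beta_0$. By Markov's inequality, the best of $n$ samples satisfies the theorem with high probability.
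\end{proof}

\subsection{Exponents Between $1$ and $2$}\label{sec:small}
\begin{proof}[Proof of Theorem~\ref{thm:lagr} for $1<p<2$]
We reduce to the exponent $2$, using the scales $\mathcal T$ of Section~\ref{sec:lp}. Replace each edge $e$ by an edge of length $y_e$, followed in series by $\ell$ bundles of parallel edges. Bundle $i$ has one edge for each $\tau\in\mathcal T$. This edge has length $\tau^{p-1}c_e(i)$, and cost $\tau^{p/2-1}c_e(i)$ in a new coordinate $(i,\tau)$.

Given a path $Q$ of $G$, always choose the scale $\tau_i\in[c_i(Q),2c_i(Q))$ in bundle $i$ (any scale if $c_i(Q)=0$). The resulting path has length at most $y(Q)+2\|c(Q)\|_p^p$ and squared $\ell_2$-cost at most $\|c(Q)\|_p^p$. Apply the theorem with exponent $2$ to the new graph, and let $P$ be the corresponding path of $G$. Let $u_{i,\tau}$ be the part of $c_i(P)$ for which the scale $\tau$ was chosen. Then
\[
y(P)+\sum_iA_i=O(d_y(s,t)),\qquad\text{where }A_i=\sum_\tau\bigl(\tau^{p-1}u_{i,\tau}+H^{-1}\tau^{p-2}u_{i,\tau}^2\bigr).
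\]
We have $u_{i,\tau}\le A_i\tau^{1-p}$ and $u_{i,\tau}\le\sqrt{HA_i}\,\tau^{1-p/2}$. Use the first bound for $\tau>(A_i/H)^{1/p}$ and the second for the other scales. Both series are geometric, so $c_i(P)=O(A_i^{1/p}H^{1-1/p})$. Thus $H^{1-p}\|c(P)\|_p^p=O(\sum_iA_i)$.
\end{proof}

\section{Algorithms for $\ell_p$-Group ATSP and $\ell_p$-Group Steiner Tree}\label{sec:group}
\begin{proof}[Proof of Theorem~\ref{thm:group}]
If $p=1$, replace each $c_e$ by the scalar $\|c_e\|_1$. All norms agree on scalars, so we may assume $p>1$.

We begin with Group ATSP. The case $\opt=0$ is solved by examining the strongly connected components of the zero-cost edges. Otherwise, guess $\Delta\in[\opt,2\opt]$ and a vertex $s\in R_1$ on an optimal tour. After removing redundant cycles, this tour has at most $nk$ edges.

We add closed walks through $s$ until every group is visited. Let $z$ be the total cost vector of the walks so far, and suppose that $k'\ge1$ groups are unvisited. Form a DAG on the triples $(v,i,r)$ with $v\in V$, $0\le i\le nk$ and $0\le r\le k'$.
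\begin{itemize}
\item For each $e=(u,v)\in E$, join $(u,i,r)$ to $(v,i+1,r)$. This edge has cost $c_e/\Delta$ and length $\langle z^{p-1},c_e\rangle/(\|z\|^{p-1}\Delta)$, or length $0$ if $z=0$.
\item For each unvisited group $R$ and each $v\in R$, join $(v,i,r)$ to $(v,i,r+1)$ by a \emph{check-in} edge. It has length $0$, and cost $(k')^{-1/p}$ in a new coordinate reserved for $R$.
\item The source is $(s,0,0)$. All vertices $(s,i,k')$ are joined to a new sink by free edges.
\end{itemize}
The optimal tour, with one check-in at each unvisited group, is a path of weight at most $3$; its length is at most $1$ by H\"older's inequality. Theorem~\ref{thm:lagr} therefore yields a closed walk $P$ with $n_R$ check-ins at group $R$, where $\sum_Rn_R=k'$ and
\[
\langle z^{p-1},c(P)\rangle=O(\|z\|^{p-1}\Delta),\qquad\|c(P)\|^p=O(H^{p-1}\Delta^p),\qquad\sum_Rn_R^p=O(H^{p-1}k').
\]
If $k''$ of the numbers $n_R$ are nonzero, then $(k')^p\le(k'')^{p-1}\sum_Rn_R^p$. So $P$ visits $k''=\Omega(k'/H)$ new groups, and we finish within $F=\Theta(H\log k)$ rounds.

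By \eqref{eq:elem}, each round increases $\|z\|^p$ by $O(\|z\|^{p-1}\Delta+H^{p-1}\Delta^p)$. The final vector $z$ therefore satisfies
\[\|z\|^p=O\bigl(F\|z\|^{p-1}\Delta+FH^{p-1}\Delta^p\bigr).\]
Hence $\|z\|=O(H\log k)\cdot\opt$.

For Group Steiner Tree, use the standard reduction, as in~\cite{MOT}, that orients each edge both ways. A tree yields a closed walk with twice its cost vector. Conversely, the edges of a closed walk contain a tree on the same vertices that is no more expensive in any coordinate.
\end{proof}

\begin{remark}
For $p=\infty$, use the same DAG with no lengths and with check-in cost $1$. Theorem~\ref{thm:all} gives a walk of cost at most $A\Delta$ that checks in at most $A$ times at each group, where $A=O(\log^9n\log(\ell+k))$. It visits at least $k'/A$ new groups. So both group problems have a polynomial-time $O(A^2\log k)$ approximation for $p=\infty$.
\end{remark}

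\end{document}
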